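\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}

\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Nearly periodic discs and Weyl's law]{Nearly periodic discs in the four billiards and the remainder in Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the outer length, outer, symplectic, and Birkhoff billiards, and show that each of them comes exponentially close to violating the Ivrii conjecture. For a generic smooth oval and every $\eps>0$, there are arbitrarily large $n$ and discs of radius $n^{-\eps}$ in the phase space all of whose points return, after $n$ steps, to within $e^{-n}$. We deduce that, for a generic smooth strictly convex plane domain, the remainder in the two-term Weyl law is not $O(\lambda/(\log\lambda)^{1+\eps})$ for any $\eps>0$.
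\end{abstract}

\maketitle

\section{Introduction} \label{sect:int}

The outer length billiard \cite{ACT,AT,BBF,BT} is the most recent of four twist maps attached to a plane oval, that is, to a closed $C^\infty$ curve of positive curvature. Its periodic orbits are the critical points of the perimeter on circumscribed polygons. Replacing the perimeter by the area gives the outer billiard, and passing to inscribed polygons gives the Birkhoff and the symplectic billiards. This paper is about a question common to all four: how close can such a map come to having an open set of periodic points?

According to the Ivrii conjecture, the periodic points have measure zero. Bialy and Tabachnikov \cite{BT} recently proved that, for the outer length billiard, the points of periods 3 and 4 contain no disc. For the Birkhoff billiard these two periods were settled in \cite{Ry,GK}.

The conjecture comes from spectral theory. Let $\lambda_j^2$ be the Dirichlet eigenvalues of the domain $\Omega$ bounded by an oval, and write
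\begin{equation} \label{eq:weyl}
\#\{j:\lambda_j\le\lambda\}=\frac{|\Omega|}{4\pi}\lambda^2-\frac{|\partial\Omega|}{4\pi}\lambda+R(\lambda).
\end{equation}
Ivrii \cite{Iv} proved that $R(\lambda)=o(\lambda)$ if the periodic billiard orbits have measure zero, and this hypothesis holds for a generic domain \cite{PS}. For the disc one has $R(\lambda)=O(\lambda^{2/3})$, see \cite{CdV}. To improve $o(\lambda)$ in general one needs a quantitative form of the conjecture: a bound on the measure of the points that nearly return.

We show that, for a generic oval, there is very little room for such a bound. Theorem \ref{thm:disc} in Section \ref{sect:disc} states that, for each of the four billiard maps $T$, every $\eps>0$, and infinitely many $n$,
$$
\operatorname{dist}(T^nz,z)<e^{-n}\quad\text{for all $z$ in a disc of radius } n^{-\eps}.
$$
Theorem \ref{thm:weyl} in Section \ref{sect:weyl} is the spectral consequence: for a generic oval and every $\eps>0$,
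$$
\limsup_{\lambda\to\infty}\ \frac{(\log\lambda)^{1+\eps}}{\lambda}\,|R(\lambda)|=\infty .
$$
Here ``generic'' means residual in the $C^\infty$ topology. We do not decide the Ivrii conjecture itself: our discs shrink, and the error is not zero.

The closest earlier results that we know of are the following. Lazutkin and Terman \cite{LT} found, for each $\kappa<1$, a convex domain for which $R(\lambda)$ is not $O(\lambda^\kappa)$. Callis \cite{Ca} proved that the Birkhoff tables with a periodic orbit whose return map is tangent to the identity to a given finite order are dense. In our examples the order of tangency grows linearly with the period, and the neighborhood on which the tangency is effective shrinks more slowly than any power of the period. The exponent $1$ in Theorem \ref{thm:weyl} should be compared with B\'erard's upper bound $O(\lambda/\log\lambda)$ for closed surfaces without conjugate points \cite{Be}, and with the logarithmic gains obtained in \cite{CG} for most Riemannian metrics.

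Section \ref{sect:form} puts the four billiards into a common form. In Section \ref{sect:curve} we show that the ovals with an invariant curve of periodic points are dense, and we turn such a curve into a separatrix. Such ovals were constructed near the circle in \cite{BT} for the outer length billiard, and their density for the Birkhoff billiard is due to Kaloshin and Zhang \cite{KZ}.

In Section \ref{sect:jet} we extend the theorem of Callis to the four billiards, with an additional non-degeneracy that we need. We use the rescaling to H\'enon-like maps developed in \cite{GST,BeT}.

The main step is made in Section \ref{sect:disc}. There we use one arc of the table to cancel the Birkhoff invariants of an elliptic orbit. This idea is Treschev's \cite{Tr}, see also \cite{WZ}; we apply it at a rational rotation number, with bounds polynomial in the denominator. Section \ref{sect:weyl} is a quantitative version of the clustering of eigenvalues caused by periodic orbits \cite{DG,SV}.

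\section{Generating functions, variations of the table} \label{sect:form}

Choose an origin inside the oval $\g$. Let $u(x)$, $x\in\R/2\pi\Z$, be the radial function of $\g$ for the two inner billiards, and its support function for the two outer ones. With $\omega=x_2-x_1$, define $\cS(x_1,u_1;x_2,u_2)$ by
$$
\begin{array}{ll}
-\sqrt{u_1^2+u_2^2-2u_1u_2\cos\omega} & \text{(Birkhoff)},\\[4pt]
-u_1u_2\sin\omega & \text{(symplectic)},\\[4pt]
\big(2u_1u_2-(u_1^2+u_2^2)\cos\omega\big)/(2\sin\omega) & \text{(outer)},\\[4pt]
(u_1+u_2)\tan(\omega/2) & \text{(outer length)}.
\end{array}
$$
The sum of $\cS$ over a polygon is its perimeter or its area, up to a constant factor. Hence $S(x_1,x_2)=\cS(x_1,u(x_1);x_2,u(x_2))$ generates the billiard map:
$$
T(x_1,y_1)=(x_2,y_2),\qquad y_1=-S_1(x_1,x_2),\quad y_2=S_2(x_1,x_2).
$$
The map preserves $dx\wedge dy$. We only use orbits with small $\omega>0$.

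We call a sequence $x_j$ a \emph{chain}, its terms \emph{vertices}, and the sum of $\cS$ along it the \emph{action}. A vertex is \emph{at height} $h$ if $u(x_j)$ is replaced by $u(x_j)+h$ in the action. The derivative of the action with respect to the height of a vertex is the \emph{weight} $w$ of this vertex.

\begin{lemma} \label{lm:basic}
\emph{(a)} $S$ extends smoothly across the diagonal as an antisymmetric function, and $S_{12}=-(x_2-x_1)\,c(x_1,x_2)$, where $c$ is smooth, symmetric, and positive near the diagonal.

\emph{(b)} If $x_-<x<x_+$ are close consecutive vertices, then the weight of $x$ satisfies $|w|\asymp x_+-x_-$.
\end{lemma}

\begin{proof}
Smoothness and antisymmetry are seen from the formulas; in the first case one takes the signed length. In the four cases $-S_{12}$ equals
$$
\frac{|\dot\g_1||\dot\g_2|\sin\theta_1\sin\theta_2}{l},\qquad [\dot\g_1,\dot\g_2],\qquad \frac{l_1l_2}{\sin\omega},\qquad \frac{(l_1+l_2)\tan(\omega/2)}{\sin\omega}.
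$$
Here $l$ is the length of the chord, $\theta_i$ are its angles with $\g$, $l_i$ are the lengths of the tangent segments, and the bracket is the determinant. Since the curvature is positive, each expression has a simple zero on the diagonal.

The weight is, respectively, the radial component of the difference of the unit vectors along the two chords, $-u(x_-)\sin\omega_--u(x_+)\sin\omega_+$, the length of the side tangent at $x$, and $\tan(\omega_-/2)+\tan(\omega_+/2)$. Here $\omega_\pm=|x_\pm-x|$. This gives (b).
\end{proof}

We write $X_H=(-H_y,H_x)$. Let $T_\nu$ be the billiard map of the table $u+\nu$. Suppose that $\nu$ is supported near a vertex of an orbit, away from the two adjacent vertices. For $z=(x,y)$ near the phase point at this vertex, put
$$
\cK_\nu=T^{-1}\circ T_\nu^2\circ T^{-1}.
$$
Changing the table amounts to inserting $\cK_\nu$ at this vertex.

\begin{lemma} \label{lm:kick}
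One has $\cK_\nu(z)=\Phi(z,\nu(\hat x),\nu'(\hat x))$, where $\hat x=\Xi(z,\nu(\hat x))$. The maps $\Phi,\Xi$ do not depend on $\nu$, and $\Phi(z,0,0)=z$, $\Xi(z,0)=x$. They are smooth, and they are analytic if $u$ is analytic near the three vertices. The part of $\cK_\nu-\id$ linear in $\nu$ is $X_{w\nu}$, where $w=w(z)$ is the weight.
\end{lemma}

\begin{proof}
The new middle vertex $\hat x$ is found from $T^{-1}z$ by an equation that involves only $\nu(\hat x)$. The next phase point is found from equations that involve $\nu(\hat x)$ and $\nu'(\hat x)$. Since $S_{12}\ne0$, the implicit function theorem applies to both. The first variation of the action of the two edges is $w\nu(x)$, and the first variation of a generating function is the Hamiltonian of the first variation of the map.
\end{proof}

\section{Invariant curves of periodic points and separatrices} \label{sect:curve}

In this section we perturb an arbitrary oval twice. Both times we find the new table as a level curve of an action, regarded as a function of the position and the height of one vertex.

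\begin{proposition} \label{prop:curve}
Every oval is a $C^\infty$ limit, as $q\to\infty$, of ovals having a smooth invariant graph that consists of periodic points with rotation number $1/q$.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:basic}, the Euler--Lagrange expression is
$$
\mathcal E(x_-,x,x_+)=S_2(x_-,x)+S_1(x,x_+)=-\int_{x_-}^{x_+}(s-x)\,c(x,s)\,ds .
$$
For this proof, replace $x$ by the Lazutkin parameter of period $1$, in which $c(x,x)=c_0$ is constant. By symmetry, $c(x,s)=c_0+O((s-x)^2)$.

We look for $\phi(\theta,t)=\theta+O(t)$, with $\phi-\theta$ periodic in $\theta$, such that
$$
\mathcal E[\phi]:=\mathcal E\big(\phi(\theta-t,t),\phi(\theta,t),\phi(\theta+t,t)\big)=O(t^\infty).
$$
One has $\mathcal E[\phi]=-c_0t^3\phi_\theta\phi_{\theta\theta}+O(t^4)$, so $\phi=\theta$ gives $O(t^4)$. Suppose that $\mathcal E[\phi]=t^{k+3}e(\theta)+O(t^{k+4})$ with $k\ge1$. Then $e$ has zero mean, because
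$$
\int_0^1\mathcal E[\phi]\,\phi_\theta\,d\theta=\int_0^1\frac{d}{d\theta}S\big(\phi(\theta,t),\phi(\theta+t,t)\big)\,d\theta=0.
$$
Adding $t^kg(\theta)$ to $\phi$ changes $\mathcal E[\phi]$ by $-c_0t^{k+3}g''+O(t^{k+4})$, so $e$ can be removed. Induction and Borel's lemma give $\phi$.

Call a family of functions, indexed by $q$, \emph{moderate} if each of its derivatives is $O(q^C)$ for some $C$, and \emph{negligible} if each of its derivatives is $O(q^{-C})$ for all $C$. The chain $x_j=\phi(\theta+j/q,1/q)$, $j=0,\dots,q$, is critical up to a negligible error. Put $\dot x_j=\partial_\theta x_j=1+O(1/q)$. Differentiate the Euler--Lagrange equations in $\theta$ and sum by parts. This shows that the second variation of the action on $\delta x_j=t_j\dot x_j$, $t_0=t_q=0$, is
$$
-\sum_j S_{12}(x_j,x_{j+1})\,\dot x_j\dot x_{j+1}\,(t_{j+1}-t_j)^2
$$
up to a negligible multiple of $\sum t_j^2$. The coefficients are of order $1/q$, so the inverse of the Hessian is $O(q^3)$. The action is moderate in the $q^{-2}$-neighborhood of the chain. Therefore Newton's method applies in a ball of polynomially small radius.

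We obtain, for every $x$ and $|h|\le q^{-C}$, a unique nearby critical chain with the end vertices $x$ and $x+1$, both at height $h$. Its action $L(x,h)$ is moderate, $L_x(x,0)$ is negligible, and $|L_h|\asymp1/q$ by Lemma \ref{lm:basic}. We call the chain with $h=0$ the \emph{loop at} $x$. It is a periodic orbit if and only if $L_x(x,0)=0$. In that case, by uniqueness, it is also the loop at each of its vertices. All this remains true after a negligible change of the table.

Let $\ell=L(0,0)$. The equation $L(x,\nu(x))=\ell$ has a negligible solution. Suppose that we add to $u$ a negligible function $\nu$ supported in an arc of length at most $0.9/q$. For $x$ in this arc the inner vertices of the chain avoid the arc, so the loop at $x$ for the new table has action $L(x,\nu(x))$.

First add the solution of $L(x,\nu)=\ell$, cut off so that it is unchanged on $[0.1/q,0.8/q]$ and is supported in $[0,0.9/q]$. The loops at the points of $[0.1/q,0.8/q]$ become periodic orbits of action $\ell$. Their vertices fill intervals, one of which contains $[1.15/q,1.75/q]$.

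Now solve $L(x,\nu)=\ell$ for the new table on $[0.6/q,1.3/q]$. The solution vanishes on the intervals just mentioned, in particular near both ends. Extend it by zero and add it to the table. The periodic orbits already constructed survive, and the loops at all points of $[0.1/q,1.3/q]$ are now periodic. Their vertices fill the circle, so all loops are periodic. They form the required graph.
\end{proof}

\begin{proposition} \label{prop:sep}
An oval with a graph as in Proposition \ref{prop:curve} is a $C^\infty$ limit of ovals with the following property. The map $T^q$ has a hyperbolic fixed point $P$ with positive multipliers, and $W^u(P)$ and $W^s(TP)$ have a common branch $\Lambda$. The curves $T^j\Lambda$, $0\le j<q$, are graphs over the $q$ arcs into which the orbit of $P$ divides the circle.
\end{proposition}

\begin{proof}
Let $\Gamma=\{y=g_0'(x)\}$ be the graph, $f$ the induced diffeomorphism of the circle, and $\bar y=y-g_0'(x)$. Along $\Gamma$, the matrix $DT$ in the coordinates $(x,\bar y)$ is triangular with positive entries. Since $T^q$ preserves area and fixes $\Gamma$ pointwise,
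$$
T^q(x,\bar y)=\big(x+\tau(x)\bar y+O(\bar y^2),\ \bar y-\tfrac12\tau'(x)\bar y^2+O(\bar y^3)\big),\qquad \tau>0 .
$$

Add $\mu^2\nu_0$ to $u$, where $\nu_0$ is supported in a short arc about a point $x_*$. Let $W(x)$ be the sum of $w\nu_0$ over the periodic orbit through $x$. Choose $\nu_0$ so that $W$ attains its minimum only on the $f$-orbit of $x_*$, and so that this minimum is non-degenerate. Put $\bar y=\mu Y$. By Lemma \ref{lm:kick}, the $q$th iterate $F_\mu$ of the new map is
\begin{equation} \label{eq:pend}
F_\mu(x,Y)=(x,Y)+\mu\big(\tau Y,\ W'-\tfrac12\tau'Y^2\big)+O(\mu^2).
\end{equation}
The vector field here has the integral $\frac12\tau Y^2-W$. Its saddles over $x_*$ and $f(x_*)$ are joined by a separatrix $Y=Y_0(x)>0$.

As $\mu\to0$, the iterate $F_\mu^{\lfloor1/\mu\rfloor}$ converges in $C^\infty$ to the time-one map of this field. Hence $F_\mu$ has a hyperbolic fixed point $P$ near the first saddle, and $TP$ is near the second one. Compact pieces of invariant manifolds depend continuously on the map. So $W^u(P)$ and $W^s(TP)$ contain graphs $Y=Y_0+o(1)$, in the $C^\infty$ sense, each reaching to within any fixed distance of the opposite saddle.

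Fix a closed arc $\Delta\subset(x_*,f(x_*))$. Interpolating, we get a graph $\Lambda=\{y=g'(x)\}$ from $P$ to $TP$ with $Y=Y_0+o(1)$. It coincides with $W^u(P)$ to the left of the middle third of $\Delta$, and with $W^s(TP)$ to the right of it. We shall make $\Lambda$ invariant by changing the table on $f(\Delta)$.

For $x\in f(\Delta)$, let $B(x,h)$ be the critical value of
$$
g(x_0)+(\text{action of }x_0,\dots,x_q)-g(x_q-2\pi),
$$
where $x_1=x$ is at height $h$, and all other vertices are free. The critical chain starts and ends on $\Lambda$. For $\mu=h=0$ it is a periodic orbit, and it is non-degenerate because $\Gamma$ is transverse to the verticals. So $B$ is well defined, and $B_h\ne0$ by Lemma \ref{lm:basic}.

Let $\ell$ be the action of the periodic orbit of $P$. Where $\Lambda$ is invariant, $B(x,0)$ is locally constant. Following $W^u(P)$ back to $P$, and $W^s(TP)$ forward to $TP$, we see that $B(x,0)=\ell$ near both ends of $f(\Delta)$. For $\mu=0$ the function $B(x,0)$ is constant, and its first variation with respect to $g$ vanishes, since $x_q-2\pi=x_0$. As $g-g_0=O(\mu)$, we get $B(x,0)-\ell=O(\mu^2)$ in $C^\infty$.

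Thus $B(x,\nu(x))=\ell$ defines a function $\nu=O(\mu^2)$ with compact support inside $f(\Delta)$. Add it to the table. The critical chains become orbits, so $\Lambda$ is invariant under $T^q$. By \eqref{eq:pend}, the points of $\Lambda$ over $\Delta$ move to the right by $\mu(\tau Y_0+o(1))>0$. Hence $\Lambda\subset W^u(P)\cap W^s(TP)$. The curves $T^j\Lambda$ are $C^1$-close to $\Gamma$, and so they are graphs.
\end{proof}

\section{Periodic orbits with a prescribed jet} \label{sect:jet}

An orbit that follows the separatrix and spends a long time near $P$ is very sensitive to the table. We use this to prescribe a finite jet of the return map by a small perturbation.

Take an oval as in Proposition \ref{prop:sep}, and let $y=g'(x)$ be the equation of $\Lambda$. Choose a short closed arc $J$ under $\Lambda$ such that the projections of $T^j(\Lambda|_J)$, $j\ne0$, stay at a positive distance from $J$.

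\begin{lemma} \label{lm:pass}
There are integers $n_k\to\infty$ and numbers $\delta_k\to0$ with the following property. For $x,x'\in J$, bounded $U,U'$, and large $k$, there is a smooth family of critical chains with $n_k$ edges from the vertex $x$ at height $\delta_kU$ to the vertex $x'$ at height $\delta_kU'$. Their inner vertices avoid $J$, and their action is
$$
\mathrm{const}+g(x')-g(x)+\delta_k\big[a(x)b(x')+w^+(x)U+w^-(x')U'+o(1)\big].
$$
Here $o(1)$ is meant in $C^\infty$, and $a'$, $b'$, and $w^++w^-$ do not vanish on $J$.
\end{lemma}

\begin{proof}
By Sternberg's theorem \cite{St,BLW}, there are smooth area preserving coordinates $(s,t)$ near $P$ in which
$$
T^q(s,t)=(se^{\beta(st)},te^{-\beta(st)}),\qquad \beta(0)>0 .
$$
We take this chart to be a small square. Choose $i_\pm>0$ so that $T^{i_+}$ takes $\Lambda|_J$ into the axis $s=0$, and $T^{-i_-}$ takes it into the axis $t=0$. By area preservation,
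\begin{align*}
T^{i_+}(x,g'(x)+\bar y)&=\big(-\bar y/a'(x)+O(\bar y^2),\ a(x)+O(\bar y)\big),\\
T^{-i_-}(x',g'(x')+\bar y')&=\big(b(x')+O(\bar y'),\ \bar y'/b'(x')+O(\bar y'^2)\big),
\end{align*}
where $a'b'\ne0$. Put $n_k=i_++qk+i_-$, $\delta_k=e^{-k\beta(0)}$, $\bar y=\delta_kY$, and $\bar y'=\delta_kY'$. Then $k\beta(st)=k\beta(0)+O(k\delta_k)$. Hence the equations saying that $T^{n_k}$ takes the first point to the second converge in $C^\infty$ to
$$
Y=-a'(x)b(x'),\qquad Y'=a(x)b'(x').
$$
This proves the lemma for $U=U'=0$.

Now let the first vertex be at height $h$. The edges that leave it define a curve in the phase space over the next vertex. The $T$-preimage of this curve is $O(h)$-close to the vertical over $x$. The same holds at the last vertex. So the limit equations do not change, and the implicit function theorem gives the chains.

The derivative of the action in the height of the first vertex is a partial derivative of $\cS$ on the first edge. It converges to its value $w^+(x)$ on $\Lambda$. Likewise one gets $w^-(x')$ at the last vertex, and $w^++w^-$ is the weight along $\Lambda$. Integrating in $U$ and $U'$ gives the formula.
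\end{proof}

Let $\mathcal J_K$ be the manifold of $K$-jets at the origin of area preserving maps of the plane; the origin need not be fixed. Its tangent space at the identity consists of the polynomial Hamiltonians of degree at most $K+1$, modulo constants.

\begin{lemma} \label{lm:span}
Let $\xi_1,\dots,\xi_{K+2}$ be functions that vanish at the origin and have pairwise independent differentials there, and let $w_j(0)\ne0$. Then the Hamiltonians $w_j\xi_j^d$, $1\le d\le K+1$, span the tangent space of $\mathcal J_K$ at the identity.
\end{lemma}

\begin{proof}
The $d$th powers of $d+1$ pairwise independent linear forms span the homogeneous polynomials of degree $d$. Use descending induction on $d$.
\end{proof}

\begin{proposition} \label{prop:jet}
For every $K\ge1$, the ovals that have a periodic orbit with the following properties are $C^\infty$-dense.
\begin{enumerate}
\item[(a)] The $K$-jet of the return map is the identity.
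\item[(b)] The orbit has $K+3$ vertices, pairwise more than three steps apart, each of which is visited once per period. The differentials of these vertices, as functions of the initial point, are pairwise independent.
\item[(c)] The oval is analytic near all vertices of the orbit.
\end{enumerate}
\end{proposition}

\begin{proof}
By Section \ref{sect:curve}, we may start with an oval to which Lemma \ref{lm:pass} applies. Fix an odd number $m\ge K+3$ and a point $\bar x$ inside $J$. For small $\sigma>0$, put $x_j=\bar x+3\sigma j$, $j=0,\dots,m-1$, with the indices understood cyclically. On the $j$th \emph{window} use the coordinate $\xi=(x-x_j)/\sigma\in[-1,1]$.

Let $\varkappa=a'(\bar x)b'(\bar x)$. Given functions $V_j$, define $U(x)$ on the $j$th window by
$$
a(x)b(x_{j+1})+a(x_{j-1})b(x)+(w^++w^-)(x)\,U(x)=-\varkappa\sigma^2V_j(\xi).
$$
Cut $U$ off outside the windows, and add $\delta_kU$ to the table. For fixed $\sigma$ and bounded $V_j$, this perturbation tends to zero in $C^\infty$ as $k\to\infty$.

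The action in Lemma \ref{lm:pass}, with $U=U(x)$ and $U'=U(x')$, generates the new map $T^{n_k}$ from the $j$th window to the next one. Write
$$
a(x)b(x')=\big(a(x)-a(x_j)\big)\big(b(x')-b(x_{j+1})\big)+a(x)b(x_{j+1})+a(x_j)b(x')+\mathrm{const}.
$$
Move the terms that depend only on $x'$ to the next step, and divide by $-\varkappa\sigma^2\delta_k$. These operations are changes of the momentum coordinate. As $k\to\infty$, and then $\sigma\to0$, the generating function converges in $C^\infty$ to $-\xi\xi'+V_j(\xi)$. So, near the origin, the return map $T^{mn_k}$ converges to
$$
H_{V_{m-1}}\circ\dots\circ H_{V_0},\qquad H_V(\xi,\eta)=(\eta+V'(\xi),-\xi).
$$

Take $V_j=\cos(2\pi/m)\,\xi^2+v_j(\xi)$, where $v_0=0$ and the other $v_j$ are small polynomials of degree at most $K+1$. The convergence holds with the derivatives in their coefficients. For $v=0$, each factor is linearly conjugate to the rotation through $2\pi/m$, and the product is the identity. Since $m$ is odd, the $\xi$-coordinates at the $m$ steps are pairwise independent linear forms.

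By Lemma \ref{lm:span}, the map from $v$ to the $K$-jet of the product is a submersion at $v=0$. Hence, for small $\sigma$ and all large $k$, there is a small $v$ for which the $K$-jet of the actual return map is the identity. This gives (a), and the vertices in the windows satisfy (b).

Finally, in a very small neighborhood of each vertex, replace $u$ by its Taylor polynomial of degree $r\ge K+1$, using a cutoff. This change is $C^r$-small, and it preserves (a) and (b).
\end{proof}

\section{Nearly periodic discs} \label{sect:disc}

To speak of distances, we represent a phase point by the directions of the normals to $\g$ at two consecutive vertices. We can now state the first main result.

\begin{theorem} \label{thm:disc}
There is a residual set of ovals with the following property. For each of the four billiards and each $\eps>0$, there are infinitely many $n$ for which the phase space contains a disc of radius $n^{-\eps}$ on which $\operatorname{dist}(T^nz,z)<e^{-n}$.
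\end{theorem}

The idea is as follows. We make the return map of a periodic orbit agree, to a fixed order $K$, with the rotation through $2\pi/M$, where $M$ is much larger than $K$. Below degree $M$, the only obstruction for its $M$th iterate to be the identity is a function of the radius. This is a function of one variable, so one arc of the table can cancel it. The cancellation costs a fixed power of $M$, and on a disc of radius $M^{-\eps}$ this loss is outweighed by the factor $M^{-\eps K}$.

\begin{proposition} \label{prop:main}
Fix one of the four billiards, $\eps\in(0,1)$, $r\ge2$, and a non-empty $C^r$-open set of ovals. This set contains an oval $\g$ that has a periodic point of some period $n_0$, with a chart $z$ centered at this point, for which the following holds. There are ovals $\g_M$, converging to $\g$ in $C^r$ as $M\to\infty$, whose maps $F=T^{n_0}$ satisfy, with $\rho=M^{-\eps}$,
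\begin{align}
&|F^j(z)|\le\rho,\quad \|DF^j(z)\|\le2 \quad (0\le j\le M), \label{eq:bdd}\\
&|F^M(z)-z|\le(|z|/\rho)^{M-1},\quad \|DF^M(z)-I\|\le2^{-M} \label{eq:close}
\end{align}
for all $|z|\le\rho/8$.
\end{proposition}

\begin{proof}
Fix $K\ge r+10/\eps$, and take the oval and the orbit from Proposition \ref{prop:jet}. Let $x_0$ be one of the vertices in (b), and let $z=(x-x_0,y-y_0)$ be the coordinates at this vertex. Below, the constants do not depend on $M$.

Let $\cR$ be the rotation through $2\pi/M$. Near the other $K+2$ vertices in (b), add to $u$ polynomials of degree at most $K+1$ multiplied by fixed cutoffs. By Lemmas \ref{lm:kick} and \ref{lm:span}, the $K$-jet of the return map is a submersive function of their coefficients. So we can choose these coefficients, tending to zero as $M\to\infty$, so that the return map is
$$
F_0(z)=\cR z+O(|z|^{K+1}).
$$
By (c), this holds uniformly in a fixed complex neighborhood of the origin.

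Put $z=\rho\zeta$, $\zeta=(\xi,\eta)$, and $Z_\pm=\xi\pm i\eta$. The polydisc $\cD=\{|Z_+|<1,\ |Z_-|<1\}$ is invariant under rotations, and $|\xi|<1$ on it. Consider the real polynomials
$$
v(\xi)=\sum_{2\le k<M/2}c_k\xi^{2k},\qquad |v|:=\sum_k|c_k|\le\delta:=M^3\rho^K\le M^{-7}.
$$
We add to the table the function
$$
\nu(x)=\frac{\rho^2}{w(0)}\,v\Big(\frac{x-x_0}{\rho}\Big),
$$
multiplied by a fixed cutoff in $\xi$ that equals $1$ for $|\xi|\le1/2$ and vanishes for $|\xi|\ge3/4$. By the Cauchy inequalities, the $C^r$ norm of this perturbation is $O(\rho^{2-r}\delta)=O(M^{-7})$.

The new return map, read two steps before $x_0$, is conjugate to $F=F_0\circ\cK_\nu$ by a diffeomorphism independent of $M$. We use this diffeomorphism as the chart. For the moment we ignore the cutoff and regard $F$ as a holomorphic map. The estimates below show that the real orbits starting in $|\zeta|\le1/4$ meet only the part $|\xi|\le1/2$, where the cutoff has no effect.

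\medskip
\noindent\emph{The $M$th iterate.} Since $\deg v<M$, one has $v^{(i)}(\xi)=O(M^i|v|)$ for $|\xi|\le1+2/M$ and $i\le2$. Let $\tilde w(\zeta)=w(\rho\zeta)/w(0)$. By Lemma \ref{lm:kick}, in the coordinates $\zeta$,
$$
\cR^{-1}F=\id+X_{\tilde wv}+O(M^2\delta^2+\rho^K)\qquad\text{on } (1+1/M)\cD .
$$
The field $X_{\tilde wv}$ is $O(M\delta)$, and its derivative is $O(M^2\delta)$. It follows that, for $j\le M$, the map $\cR^{-j}F^j$ is defined on $\cD$ and is $O(M^2\delta)$-close to the identity there. With the Cauchy inequalities, this gives \eqref{eq:bdd}. For $G=F^M$ we get, on $\cD$,
\begin{equation} \label{eq:G}
G=\id+\sum_{j=0}^{M-1}X_{(\tilde wv)\circ\cR^j}+O(M^5\delta^2+M\rho^K).
\end{equation}

Define a holomorphic function on $\cD$ by
$$
\cH(\zeta)=\int_0^1[\zeta,\,G(t\zeta)-t\zeta]\,dt,
$$
where the bracket is the determinant. If $G-\id$ were equal to $X_H$, this would be $H-H(0)$. Let $h(v)$ be the vector of the coefficients of $(Z_+Z_-)^k$, $2\le k<M/2$, in $\cH$. Let $\mathcal Lv$ be the vector of the same coefficients in $\tilde wv$. These coefficients are real, they are not changed by rotations, and each of them is bounded by the supremum of the function on $\cD$. So \eqref{eq:G} implies, in the $\ell^1$ norm,
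\begin{equation} \label{eq:h}
h(v)=M\mathcal Lv+O(M^6\delta^2+M^2\rho^K)=M\mathcal Lv+O(\delta/M).
\end{equation}

\medskip
\noindent\emph{Cancelling the radial part.} Let $\mu_k$ be the mean value of $\cos^{2k}\theta$. Then $\mu_k\ge1/(2k+1)\ge1/M$ for $k<M/2$. Write $\tilde w=1+\sum w_{ab}\,\xi^a\eta^b$, where $\sum|w_{ab}|=O(\rho)$. The mean value of $\cos^{2k+a}\theta\sin^b\theta$ is at most $\mu_k$ in absolute value. Therefore, as an operator in $\ell^1$,
$$
\mathcal L=(I+O(\rho))\operatorname{diag}(\mu_k),\qquad \|\mathcal L^{-1}\|\le2M .
$$
By \eqref{eq:h}, the continuous map $v\mapsto v-M^{-1}\mathcal L^{-1}h(v)$ takes the ball $|v|\le\delta$ into itself. By Brouwer's theorem, there is $v$ with $h(v)=0$. This $v$ defines $\g_M$.

\medskip
\noindent\emph{Conclusion.} Since $v=O(\xi^4)$, we have $F(0)=0$ and $DF(0)=\cR$. Hence $DG(0)=I$. Suppose that $G\ne\id$. As $G$ preserves area, the lowest order term of $G-\id$ is $X_H$, where $H\neq0$ is homogeneous of some degree $d\ge3$. Then $H$ is the lowest order term of $\cH$.

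Since $G$ commutes with $F$, one has $H\circ\cR=H$. If $d<M$, this forces $H$ to be a multiple of $(Z_+Z_-)^{d/2}$, which contradicts $h(v)=0$. Thus $G-\id$ vanishes to order $M-1$ at the origin.

Since $|G-\id|\le1$ on $\cD$, the Schwarz lemma gives $|G-\id|\le t^{M-1}$ on $t\cD$. This is the first inequality in \eqref{eq:close}. The second one follows from the case $t=1/4$ and the Cauchy inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Fix a billiard and an integer $m\ge1$. Consider the ovals for which, for some $n\ge m$, one has $\operatorname{dist}(T^nz,z)<e^{-n}$ on a closed disc of radius $n^{-1/m}$. This set is open.

To see that it is dense, apply Proposition \ref{prop:main} with $\eps=1/(2m)$, and put $n=n_0M$. On the disc $|z|\le e^{-2n_0}\rho/8$ we have $|F^M(z)-z|\le e^{-2n+2n_0}$. The chart distorts distances by a bounded factor. So, for large $M$, this disc contains a disc of radius $n^{-1/m}$, and the displacement on it is less than $e^{-n}$.

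The ovals form a Baire space. Take the intersection over $m$ and over the four billiards.
\end{proof}

\section{The remainder in Weyl's law} \label{sect:weyl}

In this section $T$ is the Birkhoff billiard map, and $R(\lambda)$ is defined by \eqref{eq:weyl}.

\begin{theorem} \label{thm:weyl}
For a residual set of ovals and every $\eps>0$,
$$
\limsup_{\lambda\to\infty}\ \frac{(\log\lambda)^{1+\eps}}{\lambda}\,|R(\lambda)|=\infty .
$$
\end{theorem}

We show that a wave packet launched from a nearly periodic disc returns to itself, even when its frequency is exponentially large in the period. This forces many eigenvalues to lie near an arithmetic progression.

Let $U(t)=e^{-it\mathcal A}$ be the Dirichlet wave group on $H^1_0(\Omega)\times L^2(\Omega)$, with the norm $(\|\nabla f\|^2+\|g\|^2)^{1/2}$. Here $\mathcal A(f,g)=i(g,\Delta f)$ is self-adjoint, with the eigenvalues $\pm\lambda_j$. Let $\varphi^t$ be the billiard flow of the Hamiltonian $|p|$ on the covectors $\bz=(b,p)$, $b\in\Omega$, $p\ne0$.

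For a complex symmetric $2\times2$ matrix $Q$ with $\operatorname{Im}Q>0$, put
\begin{gather*}
\psi_{\bz,Q}(X)=\lambda^{1/2}\chi(X-b)\exp\Big(i\lambda\big(p\cdot(X-b)+\tfrac12Q(X-b)\cdot(X-b)\big)\Big),\\
\Psi_{\bz,Q}=\Big(\frac{\psi_{\bz,Q}}{\lambda|p|},\ -i\psi_{\bz,Q}\Big).
\end{gather*}
Here $\chi$ is a fixed cutoff with small support, equal to $1$ near the origin. We use the following form of the construction of reflected Gaussian beams \cite{Ra}.

\begin{lemma} \label{lm:beam}
Suppose that the trajectory from $\bz$ to $\bz'=\varphi^t(\bz)$ starts and ends inside $\Omega$, and let $D\varphi^t(\bz)=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. Then
$$
U(t)\Psi_{\bz,Q}=a\,\Psi_{\bz',Q'}+O(\lambda^{-1/2}),
$$
where $Q'=(C+DQ)(A+BQ)^{-1}$ and $a^4=\det(A+BQ)^{-2}$. The error is uniform under the following conditions: the time $t$, the number of reflections, $|p|^{\pm1}$, $Q$, and $(\operatorname{Im}Q)^{-1}$ are bounded; the angles of reflection and the distances from the two ends to the boundary are bounded below; and the oval stays in a small $C^{r_0}$-neighborhood of a fixed one. Here $r_0$ is an absolute constant.
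\end{lemma}

Let us recall why the error is uniform. The approximate solution is a sum of beams, one for each chord, with phases quadratic in $X$. The Hessian of the phase solves the Riccati equation, and the amplitude solves the transport equation, which keeps $a^2\det(A+BQ)$ constant. At a reflection, the $2$-jets of the phases agree on $\R\times\partial\Omega$, and both the amplitude and this determinant change sign.

The sum satisfies the wave equation up to $O(\lambda^{-1/2})$ in $L^2$, and the boundary condition up to $O(\lambda^{-1/2})$ in $H^1$. The energy estimate for the Dirichlet problem \cite{LLT} then gives the lemma. Only a fixed number of derivatives of the boundary enter these estimates.

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
Fix $\eps\in(0,1/2)$, and take the ovals $\g_M$ from Proposition \ref{prop:main} with $r\ge r_0$. Again the constants do not depend on $M$. Put $\lambda=2^{M/2}$. Let $L\asymp M$ be the length of $M$ turns along the periodic orbit $z=0$.

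The points $|z|\le\rho/8$ are oriented chords. Let $\cZ$ be the set of $(b,p)$ such that $b$ lies in the middle third of such a chord, $p$ is directed along it, and $1\le|p|\le2$. Its volume is of order $\rho^2$. For $\bz\in\cZ$, write $\psi_\bz$ and $\Psi_\bz$ for the packets with $Q=iI$.

\medskip
\noindent\emph{The packets return.} Use the coordinates $(z,s,|p|)$, where $s$ is the distance along the chord from its initial point. After $j$ turns,
$$
\varphi^t(z,s,|p|)=(F^j(z),\ s+t-\tau_j(z),\ |p|),
$$
where $\tau_j$ is the length of these turns. Since the length is minus the action,
$$
d\tau_j=y\,dx-(F^j)^*(y\,dx).
$$
By \eqref{eq:close}, $\varphi^L$ is $O(2^{-M})$-close to the identity on $\cZ$ in the $C^1$ norm. By \eqref{eq:bdd}, the matrices $D\varphi^t$ are bounded at the moments $t\le L$ when the trajectory is in the middle part of a chord $F^j(z)$. So the matrices $Q$ and the amplitudes at these moments stay in fixed compact sets, with $\operatorname{Im}Q$ bounded below.

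Apply Lemma \ref{lm:beam} to each of the $M$ turns. As $U(t)$ is unitary, the errors add up:
$$
U(L)\Psi_\bz=a\,\Psi_{\bz',Q'}+O(M\lambda^{-1/2}),\qquad |\bz'-\bz|+|Q'-iI|+|a^4-1|=O(2^{-M}).
$$
Replacing $\Psi_{\bz',Q'}$ by $\Psi_\bz$ costs $O(\lambda2^{-M})$. Therefore
\begin{equation} \label{eq:return}
\|U(4L)\Psi_\bz-\Psi_\bz\|=O(M2^{-M/4}).
\end{equation}
Also, by direct differentiation, $(\mathcal A-\lambda|p|)\Psi_\bz=O(\lambda^{1/2})$.

Let $\Pi$ be the spectral projection of $\mathcal A$ on the eigenvalues that lie in $[\lambda/2,3\lambda]$ and within $M^{-3}$ of the progression $\frac{\pi}{2L}\Z$. By the last two estimates and the spectral theorem, $\|\Psi_\bz-\Pi\Psi_\bz\|\to0$ as $M\to\infty$, uniformly in $\bz\in\cZ$.

\medskip
\noindent\emph{Counting eigenvalues.} Embed the energy space isometrically in $L^2(\R^2,\mathbb C^3)$ by $(f,g)\mapsto(\nabla f,g)$, and regard $\Pi$ as an orthogonal projection in this space. Then $\Psi_\bz=\Psi_\bz^0+O(\lambda^{-1/2})$, where $\Psi^0_\bz=\psi_\bz\cdot(ip/|p|,-i)$. So $\|\Pi\Psi_\bz^0\|$ is bounded below.

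Plancherel's theorem in $p$, followed by integration in $b$, gives
$$
\int_{\cZ}|\langle\Psi^0_\bz,e\rangle|^2\,d\bz\le C\lambda^{-2}\|e\|^2\qquad\text{for all } e\in L^2(\R^2,\mathbb C^3).
$$
Summing over an orthonormal basis of the range of $\Pi$, we get
$$
\operatorname{rank}\Pi\ge c\lambda^2\operatorname{vol}\cZ\ge c'\lambda^2\rho^2 .
$$

The progression has $O(\lambda M)$ terms in $[0,4\lambda]$. Hence some interval of length $3M^{-3}$, whose ends are comparable to $\lambda$ and are not eigenvalues, contains at least $c''\lambda M^{-1-2\eps}$ eigenvalues. The two explicit terms in \eqref{eq:weyl} vary by $O(\lambda M^{-3})$ on this interval. Since $\log\lambda\asymp M$, at one of its ends $\lambda_*$ we have
\begin{equation} \label{eq:lower}
|R(\lambda_*)|\ge c'''\,\frac{\lambda_*}{(\log\lambda_*)^{1+2\eps}} .
\end{equation}

\medskip
\noindent\emph{Genericity.} For an integer $m\ge1$, consider the ovals for which there is $\lambda_*>m$, not an eigenvalue, with $|R(\lambda_*)|>m\lambda_*(\log\lambda_*)^{-1-1/m}$. This set is open, since the eigenvalues, the area, and the perimeter depend continuously on the oval. It is dense by \eqref{eq:lower} with $\eps=1/(3m)$ and large $M$. The intersection of these sets over $m$ is the required residual set.
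\end{proof}

\begin{remark}
{\rm
1. By \cite{Iv,PS}, a generic oval also satisfies $R(\lambda)=o(\lambda)$. Thus, generically, Ivrii's estimate is true, and it cannot be improved by more than a factor $(\log\lambda)^{1+o(1)}$. We do not know whether a gain of some power of $\log\lambda$ holds for all ovals.

2. Our perturbations are smooth but not analytic. For analytic ovals the Ivrii conjecture for the Birkhoff billiard is known \cite{SV}, and we do not know whether the two theorems hold in that class.
}
\end{remark}

\end{document}
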